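\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{\textbf{The word problem in subquadratic time on a single tape}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\DTIME}{\mathrm{DTIME}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\Build}{\mathrm{Build}}
\newcommand{\Mult}{\mathrm{Mult}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{question}{Question}

\begin{document}
\maketitle

\begin{abstract}
Bondarenko proved that a single-tape Turing machine can solve the word problem of a group in time $O(n\log n)$ exactly when the group is virtually nilpotent, and asked whether time $o(n^2)$ already forces virtual nilpotence. We show that it does not: the word problem in the Grigorchuk group has single-tape complexity $\Theta(n^{1+\alpha})$, where $\alpha\approx0.7674$. Moreover, every sufficiently regular function between $n^{1+\alpha}$ and $n^2$ is the exact single-tape complexity of the word problem in some group. For groups generated by bounded automata, we prove that time $O(n^2)$ always suffices, and that time $o(n^2)$ suffices if and only if the growth is subexponential.

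\vspace{0.2cm}\textit{2020 Mathematics Subject Classification}: 20F10, 20F69, 20E08, 03D10, 68Q25
\end{abstract}

\section{Introduction}

For a group $G$ with a finite symmetric generating set, let $\WP_G$ be the set of words equal to the identity $e$, and let $\gamma_G(n)$ be the number of elements of length at most $n$. We write $\DTIME_1(t(n))$ for the class of languages decided in time $O(t(n))$ by a deterministic Turing machine with one tape, which initially holds the input. We say that $\WP_G$ has \textit{single-tape complexity} $\Theta(t(n))$ if it belongs to this class and every such machine for $\WP_G$ has worst-case running time $\Omega(t(n))$.

Bondarenko \cite{Bon} proved that $\WP_G\in\DTIME_1(n\log n)$ if and only if $G$ is virtually nilpotent, and that $n\log\gamma_G(n)$ is a lower bound for every infinite group. In particular, exponential growth forces quadratic time. No further groups with subquadratic word problem were known, and Question~1 of \cite{Bon} asks whether the characterization persists with $o(n^2)$ in place of $O(n\log n)$.

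The test case is the first Grigorchuk group \cite{Gri}. Let $\eta\approx2.4675$ be the positive root of $x^3-x^2-2x-4$, and put $\alpha=\log2/\log\eta\approx0.7674$. The growth of this group is at most $\exp(Cn^\alpha)$ by Bartholdi \cite{Bar}, and at least $\exp(c_\epsilon n^{\alpha-\epsilon})$ for every $\epsilon>0$ by Erschler and Zheng \cite{EZ}. With these estimates, the results of \cite{Bon} place its word problem between $n^{1+\alpha-\epsilon}$ and $n^2$, and it is suggested there that the branch structure might force quadratic time. We determine the complexity, and thereby answer the question in the negative.

\begin{theorem}\label{thm:first}
The word problem in the first Grigorchuk group has single-tape complexity $\Theta(n^{1+\alpha})$.
\end{theorem}

The bound $n\log\gamma_G(n)$ is attained throughout the range from $n^{1+\alpha}$ to $n^2$. We write $f\asymp g$ if $f/g$ lies between two positive constants for large arguments.

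\begin{theorem}\label{thm:range}
Let $f:[1,\infty)\to[1,\infty)$ be a nondecreasing function such that
\[
f(2n)\leq 2f(n)\leq f(\eta n)\quad\mbox{for all large $n$.}
\]
Assume that some integer-valued function $\tilde f\asymp f$ on $\mathbb{N}$ is computable in time polynomial in $\log n$. Then there is a finitely generated group $G$ with $\log\gamma_G\asymp f$ whose word problem has single-tape complexity $\Theta(nf(n))$.
\end{theorem}

For example, $n^\beta$ for every rational $\beta\in(1+\alpha,2]$, $n^2/\log n$ and $n^2/\log\log n$ are exact complexities of word problems. The condition on $f$ is the one under which Bartholdi and Erschler \cite{BE2} construct groups of growth $\exp(f)$, and we use their groups.

Theorem~\ref{thm:first} is a special case of a statement about Grigorchuk's family $G_\omega$, where $\omega$ is a sequence over three letters. We say that $\omega$ has \textit{bounded gaps} if, for some $D$, any $D$ consecutive terms contain all three letters. We call $\omega$ \textit{efficient} if its first $k$ terms are computable in time polynomial in $k$. Every periodic sequence containing all three letters has both properties.

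\begin{theorem}\label{thm:family}
If $\omega$ is an efficient sequence with bounded gaps, then the word problem in $G=G_\omega$ has single-tape complexity $\Theta(n\log\gamma_G(n))$.
\end{theorem}

Our machine moves along the input and carries with it the portrait of the prefix already read. Portraits are a classical tool (see \cite{BGS}), and an algorithm for multiplying them is analyzed in \cite{KMS}. That about $\log\gamma_G(n)$ bits must be carried is also the content of the deterministic streaming bound in \cite{LLTX}. The point here is that a portrait of size $O(m)$ can absorb $m$ input letters in $O(m^2)$ steps on one tape.

To match the lower bound for $G_\omega$ up to a constant, we need the estimate of Erschler and Zheng without $\epsilon$. We derive it in the auxiliary Proposition~\ref{prop:growthG} by a finite version of their argument. The upper bounds, the answer to Bondarenko's question, and Theorems~\ref{thm:range} and~\ref{thm:bounded} do not depend on that proposition.

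Growth alone cannot characterize subquadratic time among all groups, since some of the groups $G_\omega$ of intermediate growth have unsolvable word problem \cite{Gri}. It does so for groups generated by bounded automata. For these groups, the multi-tape algorithm of \cite{Bon} gives time $O(n^2(\log n)^2)$ on a single tape.

\begin{theorem}\label{thm:bounded}
Let $G$ be a group generated by a bounded automaton. Then $\WP_G\in\DTIME_1(n^2)$. Moreover, $\WP_G\in\DTIME_1(o(n^2))$ if and only if $G$ has subexponential growth.
\end{theorem}

We do not determine which complexities occur strictly between $n\log n$ and $n^{1+\alpha}$. This is tied to the gap problem for the growth of groups.

\section{Turing machines with a single tape}

The running time $T(n)$ of a machine is the maximum over inputs of length at most $n$. We divide the tape into finitely many tracks when convenient. A change of the generating set replaces $T(n)$ by $O(T(Cn))$ for some constant $C$ (see the proof of \cite[Proposition~5]{Bon}), so our statements do not depend on the generators. We often use the inequality $\gamma_G(kn)\leq\gamma_G(n)^k$.

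We recall the lower bound of \cite{Bon} together with its proof, because we need it for all large $n$.

\begin{proposition}\label{prop:lower}
If a single-tape machine solves the word problem of an infinite group $G$ in time $T(n)$, then $T(n)=\Omega(n\log\gamma_G(n))$.
\end{proposition}
\begin{proof}
Fix a generator $s$, and choose a word $w_g$ of length at most $n$ for every $g$ in the ball of radius $n$. The machine accepts $w_g(ss^{-1})^nw_g^{-1}$ within $T(4n)$ steps. Hence, at one of the $n$ cell boundaries that follow the displayed factors $ss^{-1}$, the crossing sequence has length at most $T(4n)/n$. If two elements $g\neq h$ gave the same sequence, then by cutting and pasting the computations \cite{Hen}, the machine would accept a word $w_g(ss^{-1})^jw_h^{-1}\neq_Ge$. Thus $\gamma_G(n)\leq q^{T(4n)/n+1}$, where $q\geq2$ bounds the number of states.
\end{proof}

The following simulation is used in the last section.

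\begin{lemma}\label{lem:sweep}
Consider a machine with a one-way read-only input tape, a one-way write-only output tape, and several work tapes. Suppose that on an input of length $n$ it makes $T$ steps, uses $s\geq1$ work cells, and writes $\ell$ output symbols. A single-tape machine can simulate this computation, keeping the input intact, in time $O(Ts+(n+\ell)\ell)$.
\end{lemma}
\begin{proof}
Keep the work tapes and the output on extra tracks, all beginning at the position of the simulated input head. A step costs $O(s)$, and writing an output symbol costs an additional $O(\ell)$. When the input head moves, shift the extra tracks by one cell in time $O(s+\ell)$.
\end{proof}

\section{Portraits and growth of Grigorchuk groups}

\subsection{The groups $G_\omega$ and $W_\omega$}

Let $X=\{0,1\}$ and $o=111\ldots\in X^{\mathbb{N}}$. Let $V=\{e,b,c,d\}$ be the Klein four-group and $H=V\times\langle\tau\rangle$, where $\tau$ has order two. Fix a sequence $\omega=\omega_0\omega_1\ldots$ over $\{b,c,d\}$ that is not eventually constant.

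Our groups act on the right on $X^{\mathbb{N}}\times\mathbb{Z}/2$. The involution $a$ changes the first digit of a sequence. Let $\chi_i:H\to\{e,a\}$ be the homomorphism with kernel $\langle\omega_i,\tau\rangle$. For $h\in H$ and $i\geq0$, the transformation $h^{(i)}$ acts on $(1^j0\xi,\iota)$ by applying $\chi_{i+j}(h)$ to $\xi$. It fixes the points $(o,0)$ and $(o,1)$ if $h\in V$, and exchanges them otherwise. The map $h\mapsto h^{(i)}$ is an injective homomorphism. Put
\[
W_i=\langle a,H^{(i)}\rangle,\qquad W_\omega=W_0,\qquad G_\omega=\langle a,V^{(0)}\rangle.
\]
These $G_\omega$ are Grigorchuk's groups, and the first Grigorchuk group corresponds to $\omega=(dcb)^\infty$. The group $W_\omega$ is the permutational wreath product of $\mathbb{Z}/2$ and $G_\omega$ studied in \cite{BE1,BE2}.

Every $g\in W_i$ decomposes as $g=(g|_0,g|_1)\pi_g$. Here $\pi_g\in\{e,a\}$ is the action on the first digit, and the \textit{section} $g|_x\in W_{i+1}$ is the action on the rest of a point with first digit $x$. Iterating, we get sections $g|_v$ for all $v\in X^{*}$, and
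\[
(gg')|_v=g|_v\,g'|_{vg},\qquad h^{(i)}=(\chi_i(h),h^{(i+1)}).
\]

A word over $\{a\}\cup(H\setminus\{e\})$ is \textit{reduced} if the letter $a$ alternates with letters from $H$. Any word can be reduced by cancelling $aa$ and multiplying in $H$. Let $w$ be a reduced word read in $W_i$. Each letter $h\in H$ of $w$ contributes $h$ to one section and $\chi_i(h)$ to the other. After reduction, we obtain words $w_0,w_1$ for the two sections, each of length at most $(|w|+1)/2$. Iterating, we obtain reduced words $w_v$ with
\begin{equation}\label{eq:half}
|w_v|\leq 1+2^{-|v|}(|w|-1).
\end{equation}
In particular, at most $2|w|$ vertices $v$ satisfy $|w_v|\geq2$.

\begin{definition}
The \textit{portrait} of $g\in W_i$ is the following labeled binary tree. If $g\in\{a\}\cup H^{(i)}$, it is a single leaf labeled by the corresponding element of $\{a\}\cup H$. Otherwise, it has an inner root labeled by $\pi_g$, followed by the portraits of $g|_0$ and $g|_1$.
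\end{definition}

If a reduced word $w$ represents $g$, then every inner vertex $v$ satisfies $|w_v|\geq2$. So the portrait is finite, and it determines $g$. We write portraits in prefix notation, with different symbols for leaves and inner vertices, as words over a fixed alphabet.

\subsection{The size of portraits}

For $x\in\{b,c,d\}$, define
\[
u_0(x)=1,\qquad
u_{i+1}(x)=\begin{cases}u_i(x)&\mbox{if }x=\omega_i,\\ 2u_i(x)+u_i(\omega_i)&\mbox{otherwise.}\end{cases}
\]
Put $L_i=u_i(b)+u_i(c)+u_i(d)$ and $\ell_i(x)=(L_i-u_i(x))/2$. Then $L_i=\ell_i(b)+\ell_i(c)+\ell_i(d)$, $\ell_0(x)=1$, and
\begin{equation}\label{eq:L}
L_{i+1}=2L_i+u_i(\omega_i),\qquad
\ell_{i+1}(x)=\begin{cases}L_i&\mbox{if }x=\omega_i,\\ 2\ell_i(x)&\mbox{otherwise.}\end{cases}
\end{equation}
Hence $2L_i\leq L_{i+1}\leq3L_i$ and $\ell_{i+1}(x)\geq2\ell_i(x)$. Define
\[
F_\omega(n)=2^k,\quad\mbox{where $k\geq0$ is the least integer with $L_k\geq n$.}
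\]
Then $F_\omega(2n)\leq2F_\omega(n)$ and $\frac12n^{\log_32}\leq F_\omega(n)\leq n$. We call $\omega$ \textit{balanced} if there is $\delta>0$ such that $\ell_i(x)\geq\delta L_i$ for all $i$ and $x$.

\begin{lemma}\label{lem:L}
\begin{enumerate}
\item If $\omega_k\ldots\omega_{k+r-1}$ is constant, then $L_{k+r}\leq2^{r+1}L_k$.
\item If $\omega_k\ldots\omega_{k+r-1}$ is a prefix of $(dcb)^\infty$, then $L_{k+r}/(\eta^rL_k)$ lies between two absolute positive constants.
\item If $\omega$ has bounded gaps, then it is balanced, and $L_{i+1}\geq(2+\delta)L_i$ for some $\delta>0$ and all $i$.
\item If $\omega$ is a concatenation of blocks $dcb$ and $b$, then it is balanced.
\end{enumerate}
\end{lemma}
\begin{proof}
Along a constant segment, the term $u_i(\omega_i)\leq L_k$ in (\ref{eq:L}) does not change. This gives item~1.

In item~2, list the values of $u_i$ in the cyclic order $d,c,b$, starting with $\omega_i$. One step is the linear map $(p,q,r)\mapsto(p+2q,\,p+2r,\,p)$. Its matrix is nonnegative and irreducible, with characteristic polynomial $x^3-x^2-2x-4$. Hence some linear form with positive coefficients is multiplied by $\eta$ at each step, and this form is comparable to $L_i$.

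Each $u_i(x)$ is nondecreasing in $i$, and $u_{i+1}(x)\geq u_i(\omega_i)$ for all $x$. So, if $\omega_i\ldots\omega_{i+D-1}$ contains all three letters, then for every $x$
\begin{equation}\label{eq:mix}
u_{i+D}(x)\geq\max_yu_i(y)\geq L_i/3\geq3^{-D-1}L_{i+D}.
\end{equation}
Since $\ell_i(x)\geq\min_yu_i(y)$, item~3 follows from (\ref{eq:L}) and (\ref{eq:mix}).

For item~4, fix $k$, and let $j\leq k$ be the end of the last completed block $dcb$, or $j=0$ if there is none. Then $\ell_j(x)\geq L_j/81$ by (\ref{eq:mix}). The segment from $j$ to $k$ consists of $b^r$ and at most two more letters. Thus $\ell_k(x)\geq2^r\ell_j(x)$ and $L_k\leq9\cdot2^{r+1}L_j$.
\end{proof}

The next proof uses the weighted metrics of \cite{Bar,BE2}.

\begin{proposition}\label{prop:portrait}
If $\omega$ is balanced, then the portrait of an element of $W_\omega$ of length at most $n$ has $O(F_\omega(n))$ vertices.
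\end{proposition}
\begin{proof}
We give weights to the letters at each level. At level $0$, the letters $a,b,c,d$ have weight $1/2$. At level $i+1$, with $x=\omega_i$ and $\{x,y,z\}=\{b,c,d\}$, put
\[
\|a\|_{i+1}=u_i(x),\quad \|y\|_{i+1}=u_i(z),\quad \|z\|_{i+1}=u_i(y),\quad \|x\|_{i+1}=u_i(y)+u_i(z).
\]
Finally, put $\|e\|_i=0$ and $\|h\tau\|_i=\|h\|_i$ for $h\in V$. The weight of a word is the sum of the weights of its letters. The weights are subadditive on $H$, so reduction does not increase them. By (\ref{eq:L}), for every $x\in\{b,c,d\}$,
\[
\|a\|_i+\|x\|_i=\ell_i(x),\qquad \|x\|_{i+1}+\|\chi_i(x)\|_{i+1}=2\ell_i(x).
\]
Thus $\|h\|_{i+1}+\|\chi_i(h)\|_{i+1}\leq2(\|h\|_i+\|a\|_i)$ for all $h\in H$. In a reduced word $w$, every letter from $H$, except possibly the first, is preceded by $a$. Therefore
\[
\|w_0\|_{i+1}+\|w_1\|_{i+1}\leq2(\|w\|_i+\|a\|_i).
\]

Let $w$ be a reduced word of length at most $n$ at level $0$, and let $F_\omega(n)=2^k$. Since $\|a\|_i\leq L_i$, induction gives
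\[
\sum_{v\in X^k}\|w_v\|_k\leq2^k\Bigl(n+\sum_{i<k}L_i\Bigr)\leq2^{k+1}L_k.
\]
Let $\nu_v$ be the number of letters of $w_v$ that lie in $H\setminus\{\tau\}$. Such a letter and the preceding $a$ together weigh at least $\delta L_k$. Hence $\nu_v\leq1+\|w_v\|_k/(\delta L_k)$ for $v\in X^k$, and $\sum_{v\in X^k}\nu_v=O(2^k)$. The reduced words $w_{v0}$ and $w_{v1}$ together contain at most $\nu_v$ letters $a$, so their total length is at most $2\nu_v+2$. By the remark after (\ref{eq:half}), the number of inner vertices of the portrait is at most
\[
2^{k+1}+2\sum_{v\in X^{k+1}}|w_v|=O(2^k).\qedhere
\]
\end{proof}

\subsection{Lower bounds on growth}

Let $\mathcal{O}$ be the set of sequences with finitely many zeros; it is invariant under $G_\omega$. For $g\in G_\omega$ and $\xi\in\mathcal{O}$, there is a unique \textit{germ} $\Phi(g,\xi)\in V$ such that $g|_{\xi_1\ldots\xi_j}=\Phi(g,\xi)^{(j)}$ for all large $j$. Indeed, for the generators we have $\Phi(x,o)=x$ when $x\in V$, and all their other germs are trivial. For products,
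\begin{equation}\label{eq:cocycle}
\Phi(gg',\xi)=\Phi(g,\xi)\,\Phi(g',\xi g).
\end{equation}
The following elements come from \cite{BE1,BE2,EZ}.

\begin{lemma}\label{lem:jump}
Let $i\geq1$ and $x\in\{b,c,d\}\setminus\{\omega_{i-1}\}$. There is $g_{i,x}\in G_\omega$ of length at most $2L_i$ that fixes the first $i$ digits and changes the $(i+1)$th digit of every sequence. Its germ is $x$ at exactly $2^i$ points of $\mathcal{O}$, and is trivial at all other points.
\end{lemma}
\begin{proof}
Define substitutions $\zeta_j$ on words in the syllables $ab,ac,ad$ as follows. Put $\zeta_j(ay)=ayay$ for $y\neq\omega_j$. For $y=\omega_j$, put $\zeta_j(ay)=azayaz'$, where $\{y,z,z'\}=\{b,c,d\}$. We read the argument of $\zeta_j$ in $W_{j+1}$ and its value in $W_j$. Then $\zeta_j(ay)$ equals $(ya,ay)$ in the first case and $(y,aya)a$ in the second. Conjugation by $(a,e)$ turns these into $(ay,ay)$ and $(ay,ay)a$. Since $a$ commutes with diagonal elements, we get
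\[
\zeta_j(w)=(awa,w)\quad\mbox{if the syllable $a\omega_j$ occurs an even number of times in $w$.}
\]
Put $g_{i,x}=\zeta_0\zeta_1\ldots\zeta_{i-1}(ax)$. By (\ref{eq:L}), this word has $\ell_i(x)$ syllables. The word $ax$ does not contain $a\omega_{i-1}$. In $\zeta_{i-1}(ax)=axax$ every syllable occurs an even number of times, and the substitutions preserve this property. So the displayed formula applies at every step. By induction, $g_{i,x}$ fixes $X^i$, and each of its sections at level $i$ is $ax^{(i)}$ or $x^{(i)}a$. Each of these two elements changes the first digit and has exactly one nontrivial germ, equal to $x$.
\end{proof}

The next statement is proved in \cite{BE2} for the sequences used there. We include the short argument.

\begin{proposition}\label{prop:growthW}
If $\omega$ is balanced, then $\log\gamma_{W_\omega}\asymp F_\omega$.
\end{proposition}
\begin{proof}
The upper bound follows from Proposition~\ref{prop:portrait}. For the lower bound, write $g_{k,x}=s_1\ldots s_m$ with $m\leq2L_k$. By (\ref{eq:cocycle}), each of the $2^k$ points $\xi$ with nontrivial germ satisfies $\xi s_1\ldots s_j=o$ for some $j=j(\xi)$, and these indices are distinct. Take any set $A$ of such points, and insert $\tau$ after position $j(\xi)$ for every $\xi\in A$. The resulting element changes the second coordinate exactly over $A$. We obtain $2^{2^k}$ different elements of length at most $3L_k$.
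\end{proof}

In $G_\omega$ the generator $\tau$ is not available. Following \cite{Ers,EZ}, we record information in the germs modulo $\langle b\rangle$, and spread it over $\mathcal{O}$ by random products of the elements $g_{i,x}$, the quasi-cubic measures of \cite{EZ}. We omit the largest factors whose germs lie outside $\langle b\rangle$, and compensate with additional factors whose germs lie in $\langle b\rangle$.

\begin{proposition}\label{prop:growthG}
If $\omega$ has bounded gaps, then $\log\gamma_{G_\omega}\asymp F_\omega$.
\end{proposition}
\begin{proof}
The upper bound follows from Proposition~\ref{prop:portrait} and Lemma~\ref{lem:L}. We prove the lower bound.

Let $\varphi(g,\xi)$ be the image of $\Phi(g,\xi)$ in $V/\langle b\rangle=\mathbb{Z}/2$, and put $B(g)=\{\xi\in\mathcal{O}:\varphi(g,\xi)=1\}$. By (\ref{eq:cocycle}), $|B(gg')|\leq|B(g)|+|B(g')|$. Call an index $i\geq1$ \textit{good} if $\omega_{i-1}\neq b$. Put $g_i=g_{i,b}$ for good $i$, and $g_i=g_{i,c}$ otherwise. Then $B(g_i)$ is empty for good $i$, and $|B(g_i)|\leq2^i$ for all $i$. Any $D$ consecutive indices include a good one.

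Let $\delta$ be as in item~3 of Lemma~\ref{lem:L}. Fix positive integers $M$ and $s$ with $2\cdot9^{D/M}<2+\delta$ and $2^s\geq200M$. For a large $k$, put $N=2^k$ and
\[
s_j=s+\Bigl\lfloor\frac{k-j}{M}\Bigr\rfloor\quad(0\leq j\leq k),\qquad
\sigma=\sum_{j=0}^k2^{-s_j}\leq\frac1{100}.
\]
Note that $j+s_j$ is nondecreasing in $j$. Let $I_j$ consist of all positive integers $i\leq j-s_j$, together with the first $2s_j$ good indices greater than $\max(0,j-s_j)$. Then $|I_j|\geq j+s_j$ and $\max I_j\leq j+2Ds_j$.

For $1\leq t\leq N$, let $2^j$ be the largest power of two dividing $t$. Let $R_t$ be the product, in increasing order of $i$, of the elements $g_i$ over a uniformly random subset of $I_j$. The choices for different $t$ are independent. Then:
\begin{enumerate}
\item[(a)] $\Pr(\xi R_t=\xi')\leq2^{-j-s_j}$ for all $\xi,\xi'\in\mathcal{O}$;
\item[(b)] $|B(R_t)|\leq2^{j-s_j+1}$;
\item[(c)] $R_t$ has length at most $4L_{j+2Ds_j}\leq4\cdot9^{Ds_j}L_j$.
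\end{enumerate}
For (a), if two subsets first differ at $i$, then the corresponding images of $\xi$ differ in the $(i+1)$th digit. Items (b) and (c) follow by summing over $I_j$.

Take independent uniform bits $\varepsilon_1,\ldots,\varepsilon_N$, independent of the $R_t$, and put
\[
Y_t=c^{\varepsilon_t}R_t\,c^{\varepsilon_{t+1}}R_{t+1}\ldots c^{\varepsilon_N}R_N.
\]
Each $j$ corresponds to at most $2^{k-j}$ values of $t$, and $L_j\leq(2+\delta)^{j-k}L_k$. By (c), the length of $Y_1$ is at most
\[
N+4\cdot9^{Ds}L_k\sum_{j=0}^k\Bigl(\frac{2\cdot9^{D/M}}{2+\delta}\Bigr)^{k-j}\leq CL_k,
\]
where $C$ does not depend on $k$.

Call $t$ an \textit{error} if $\varphi(Y_t,o)\neq\varepsilon_t$. For $t\leq t'$, let $\xi_{t,t'}$ be the image of $o$ under the part of $Y_t$ that precedes $R_{t'}$. The generator $c$ fixes $o$, and $B(c)=\{o\}$. By (\ref{eq:cocycle}), an error at $t$ therefore requires that $\xi_{t,t'}\in B(R_{t'})$ for some $t'\geq t$, or that $\xi_{t,t'}=o$ for some $t'>t$.

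Put $q_0=1$, and $q_r=2^{-j-s_j}$ for $2^j\leq r<2^{j+1}$ and $j<k$. Then $\sum_{r=1}^{N-1}q_r\leq\sigma$. If $t'-t\geq2^j$, then one of $t,\ldots,t'-1$ is divisible by $2^j$. Apply (a) to that factor, conditioning on all the others, which act as bijections. We get $\Pr(\xi_{t,t'}=\xi)\leq q_{t'-t}$ for every $\xi$. Moreover, $\xi_{t,t'}$ is independent of $R_{t'}$. By (b), the expected number of errors is at most
\[
(1+\sigma)\sum_{j=0}^k2^{k-j}\,2^{j-s_j+1}+N\sigma\leq5\sigma N\leq N/20.
\]
By Markov's inequality, we can fix $R_1,\ldots,R_N$ so that at least $2^{N-1}$ vectors $\varepsilon$ produce at most $N/10$ errors.

The element $Y_1$ and the set of errors determine $\varepsilon$. Indeed, from $Y_t$ we recover $\varepsilon_t$, and then $Y_{t+1}=R_t^{-1}c^{\varepsilon_t}Y_t$. By the entropy bound for binomial sums, there are at most $2^{N/2}$ sets of at most $N/10$ errors. Hence $\gamma_{G_\omega}(CL_k)\geq2^{N/2-1}$, and $\log\gamma_{G_\omega}(L_k)=\Omega(2^k)$.
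\end{proof}

\section{The word problem in Grigorchuk groups}

We now construct a machine that meets the lower bound of Proposition~\ref{prop:lower}.

\begin{theorem}\label{thm:algorithm}
Let $\omega$ be efficient, balanced, and not eventually constant. Then the word problems in $W_\omega$ and $G_\omega$ belong to $\DTIME_1(nF_\omega(n))$.
\end{theorem}
\begin{proof}
It is enough to treat $W_\omega$. The machine first counts the length $n$ of the input in binary, in time $O(n\log n)$. It then computes the first $\lceil\log_2n\rceil+3$ terms of $\omega$ and the number $m=F_\omega(n)$, in time polynomial in $\log n$.

The input is processed from left to right in blocks of $m$ letters; the last block may be shorter. At the beginning of the current block, on extra tracks, the machine keeps $m$, the prefix of $\omega$, and the portrait $P$ of the element $g$ represented by the preceding blocks. By Proposition~\ref{prop:portrait}, these data occupy $O(m)$ cells. So they can be moved to the next block in $O(m^2)$ steps. At the end, the machine accepts if $P$ is the leaf $e$. There are $\lceil n/m\rceil$ blocks, so it suffices to update $P$ in $O(m^2)$ steps per block.

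Let $w$ be the reduction of the current block; it is computed in $O(m^2)$ steps. The portrait of $gw$ is written by the call $\Mult(0,w)$ of the following recursive procedures, which read $P$ once from left to right.
\begin{enumerate}
\item $\Build(i,u)$ writes the portrait of a reduced word $u$ in $W_i$. If $|u|\leq1$, write the corresponding leaf. Otherwise, write the inner label $\pi_u$, call $\Build(i+1,u_0)$ and $\Build(i+1,u_1)$, and prune.
\item $\Mult(i,u)$ reads the next symbol of $P$. If it is a leaf $s$, call $\Build(i,u')$, where $u'$ is the reduction of $su$. If it is an inner label $\pi$, write the inner label $\pi\pi_u$, call $\Mult(i+1,u_{0\pi})$ and $\Mult(i+1,u_{1\pi})$, and prune.
\item Every call reports whether its output is a single leaf. To \textit{prune} means the following. If both subcalls produced leaves, and these leaves and the inner label describe an element of $\{a\}\cup H^{(i)}$, replace the last three output symbols by the leaf of that element. This test depends only on the three symbols and $\omega_i$.
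\end{enumerate}
The sections of an element of $\{a\}\cup H^{(i)}$ lie in $\{a\}\cup H^{(i+1)}$. Hence the formula for the sections of a product shows, by induction, that the output is exactly the portrait of $gw$.

Let us count the calls. There are at most $2^{i+1}$ calls at depth $i$. By (\ref{eq:half}), their words have length at most $2+m2^{-i}$, where the extra unit accounts for the leaf label $s$. So there are $O(m)$ calls at depth at most $\log_2m$. There are $|P|=O(m)$ calls of $\Mult$ in total. A call of $\Build$ at depth greater than $\log_2m$ has a word of length at most two, so its subcalls, if any, stop at once. It follows that there are $O(m)$ calls altogether, and that
\begin{equation}\label{eq:squares}
\sum_{\mathrm{calls}}|u|^2\leq\sum_{0\leq i\leq\log_2m}2^{i+1}(3m2^{-i})^2+O(m)=O(m^2).
\end{equation}
By (\ref{eq:half}), the depth of $P$ is at most $\log_2n+1$. Hence the recursion has depth at most $\log_2n+2$, and the stored prefix of $\omega$ is long enough.

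On the single tape, we use separate tracks for $P$, the output, the prefix of $\omega$, and the recursion stack. The current position on each track is marked; on the prefix of $\omega$ it is the current depth. The stack holds a bounded number of words and flags for each depth, so its length is $O(m+\log n)=O(m)$. The output has length $O(m)$ as well, since each call writes a bounded number of symbols. Thus all the tracks fit in $O(m)$ cells.

Apart from its subcalls, a call does two things. It visits the marked positions a bounded number of times, which costs $O(m)$ steps. It also computes sections and reductions of the word $u$ at the top of the stack. With $\omega_i$ held in the finite control, this is done within $O(1+|u|)$ cells of the top of the stack, in $O(1+|u|^2)$ steps. By (\ref{eq:squares}), the update takes $O(m^2)$ steps. The total running time is $O(nm)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:family} and~\ref{thm:first}]
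A sequence with bounded gaps is balanced by Lemma~\ref{lem:L}. So Theorem~\ref{thm:family} follows from Theorem~\ref{thm:algorithm} and Propositions~\ref{prop:lower} and~\ref{prop:growthG}. For $\omega=(dcb)^\infty$, item~2 of Lemma~\ref{lem:L} gives $L_k\asymp\eta^k$, and hence $F_\omega(n)\asymp n^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
The assumptions give a constant $C$ such that, for all $n\geq1$ and integers $r\geq0$,
\begin{equation}\label{eq:f}
f(2^rn)\leq C2^rf(n),\qquad f(\eta^rn)\geq C^{-1}2^rf(n).
\end{equation}
We construct $\omega$ block by block, in the spirit of \cite{BE2}. When $\omega_0\ldots\omega_{k-1}$ is defined, we append $b$ if $\tilde f(L_k)\geq2^k$, and we append $dcb$ otherwise. Since $L_k$ has $O(k)$ digits, $\omega$ is efficient. It is balanced by Lemma~\ref{lem:L}.

We claim that $\rho_k=f(L_k)/2^k$ is bounded above and away from zero. One letter changes $\rho_k$ by a bounded factor. By the choice of blocks, $\rho_k$ is bounded above at the start of a block $dcb$, and hence also at the start of each maximal run of blocks $b$. Along such a run, however long, it increases by at most a constant factor, by item~1 of Lemma~\ref{lem:L} and (\ref{eq:f}). This gives the upper bound. Likewise, $\rho_k$ is bounded below at the start of a block $b$, and hence at the start of each maximal run of blocks $dcb$. Along such a run it decreases by at most a constant factor, by item~2 of Lemma~\ref{lem:L} and (\ref{eq:f}). The claim follows, and so $f\asymp F_\omega$.

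If $\omega$ is not eventually constant, take $G=W_\omega$ and apply Theorem~\ref{thm:algorithm} and Propositions~\ref{prop:lower} and~\ref{prop:growthW}. Otherwise $L_k\asymp2^k$ and $f(n)\asymp n$. In this case take the free group of rank two: free reduction takes quadratic time, and this is optimal by Proposition~\ref{prop:lower}.
\end{proof}

\section{The word problem in groups of bounded automata}

Now let $X$ be any finite alphabet, and let $G$ be the group generated by the states of a finite invertible automaton over $X$ (see \cite{Nek}). The automaton is \textit{bounded} if, for every state $s$, the number of $v\in X^k$ with $s|_v\neq e$ is bounded independently of $k$. Every element of $G$ then has this property, and has finitely many different sections. We use the theorem of Bondarenko and Nekrashevych \cite{BN} that such a group is contracting. This means that there is a finite set $\mathcal{N}\subset G$ such that, for each $g\in G$, we have $g|_v\in\mathcal{N}$ for all sufficiently long $v$.

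\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Choose a finite symmetric generating set $S\supseteq\mathcal{N}\cup\{e\}$ closed under sections. Let $A\geq1$ bound the number of nontrivial sections of an element of $S$ at any one level. After replacing $X$ by a power, we have $(ss')|_x\in S$ for all $s,s'\in S$ and $x\in X$. By induction, all sections at level $K$ of a product of at most $2^K$ generators lie in $S$.

Let $m=2^K$, and cut a word $w$ of length $n\geq m$ into blocks $p_1,\ldots,p_r$ of length at most $m$, where $r=\lceil n/m\rceil$. For $v\in X^K$, let $w_v$ be the word formed by the nontrivial elements among
\[
p_j|_{vp_1\ldots p_{j-1}}\in S,\qquad j=1,\ldots,r.
\]
It represents the section of $w$ at $v$. So $w=_Ge$ if and only if $w$ fixes $X^K$ and $w_v=_Ge$ for all $v\in X^K$. The block $p_j$ has at most $A|p_j|$ nontrivial sections at level $K$, and $|w_v|\leq r\leq2n/m$. Therefore
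\begin{equation}\label{eq:split}
\sum_{v\in X^K}|w_v|\leq An,\qquad \sum_{v\in X^K}|w_v|^2\leq\frac{2An^2}{m}.
\end{equation}

\textit{Quadratic time.} Fix $m\geq4A$. The tape holds a list of nonempty words, initially just the input, and the machine works on the last word $w$ of the list. If $|w|<m$, it tests $w=_Ge$ in its finite control, and rejects or erases $w$ accordingly. Otherwise, it rejects unless $w$ fixes $X^K$, and replaces $w$ by the nonempty words $w_v$. It accepts when the list is empty. Treating $w$ takes $O(|w|^2)$ steps and does not touch the rest of the list. By (\ref{eq:split}), it decreases the sum of the squared lengths of the listed words by at least $|w|^2/2$. Hence $\WP_G\in\DTIME_1(n^2)$.

\textit{Subquadratic time.} Let $G$ have subexponential growth, and let $n$ be large. The machine counts $n$ and takes for $m=2^K$ the largest power of two not exceeding $\log\log n$. Put $q=1+\lceil\log_2\gamma_G(m)\rceil$. Using the quadratic algorithm, it lists representatives of the elements in the ball of radius $m$. Making this list, finding a block in it, and computing the image of a vertex of $X^K$ and the section there all take time and space $2^{O(m)}=(\log n)^{O(1)}$. The machine proceeds as follows.
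\begin{enumerate}
\item Scan the input and output, for each block $p_j$, the $q$-bit number of its element in the list. The resulting code has length $n'=O(nq/m)=O(n)$. By Lemma~\ref{lem:sweep}, this takes $n(\log n)^{O(1)}+O(nn')$ steps.
\item For each $v\in X^K$ in turn, scan the code, keeping track of the vertex $vp_1\ldots p_j$, and output $w_v$. Reject if the final vertex is not $v$. By Lemma~\ref{lem:sweep}, this takes
\[
n(\log n)^{O(1)}+O(n'|w_v|+|w_v|^2)
\]
steps. Then run the quadratic algorithm on $w_v$ on a separate track, and reject if it rejects. Clear that track and return to the beginning of the code with the stored data. The same bound covers these operations.
\item Accept.
\end{enumerate}
There are $m^{O(1)}$ vertices in $X^K$. By (\ref{eq:split}), the total time is
\[
n(\log n)^{O(1)}+O(nn'+n^2/m)=O(n^2q/m).
\]
Since $m\to\infty$ and the growth is subexponential, $q/m\to0$. So the time is $o(n^2)$.

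Conversely, if $G$ has exponential growth, then every single-tape machine needs time $\Omega(n^2)$ by Proposition~\ref{prop:lower}.
\end{proof}

\begin{example}
The Basilica group is generated by a bounded automaton and has exponential growth (see \cite{Bon}). Its word problem therefore has single-tape complexity $\Theta(n^2)$.
\end{example}

Among infinite groups generated by bounded automata, the lower bound $n\log\gamma_G(n)$ is now known to be attained for virtually nilpotent groups \cite{Bon}, for the groups $G_\omega$ with $\omega$ periodic and containing all three letters, and for all groups of exponential growth. We leave the general case open.

\begin{question}
Does the word problem have single-tape complexity $\Theta(n\log\gamma_G(n))$ for every infinite group $G$ generated by a bounded automaton?
\end{question}

\end{document}
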